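\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\ev}{ev}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ot}{\otimes}
\newcommand{\del}{\partial}
\newcommand{\ep}{\epsilon}
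\newcommand{\ta}{\Upsilon}

\title[Change of coordinates for $q$-connections]
{Quantum differentiation and change of coordinates for $q$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a smooth algebra over the integers with a system of \'etale
coordinates, and the corresponding category of modules with flat
$q$-connection. Scholze conjectured that this category does not depend on
the coordinates, and Chatzistamatiou constructed equivalences after
inverting $2$. We work without inverting $2$. We present an explicit
operator, written in quantum partial derivatives, which converts between the
categories attached to any two coordinate systems over $\ZZ[[q-1]]$.
We then show that the conjecture is false for tensor categories: for the
coordinates $x$ and $x-1$ on the affine line, no functor between the two
categories preserves tensor products and reduces to the identity at $q=1$.
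\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a smooth $\ZZ$-algebra with \'etale coordinates
$x=(x_1,\ldots,x_d)$, called a framing. Replacing each partial derivative by
the quantum partial derivative
$$
f\ \longmapsto\ \frac{f(x_1,\ldots,qx_i,\ldots,x_d)-f(x_1,\ldots,x_d)}{qx_i-x_i}
$$
deforms the de Rham complex of $R$ over $\ZZ[[q-1]]$. It also deforms the
tensor category of vector bundles with flat connection to a tensor category
$\Conn(R,x)$ of $q$-connections. Over $\QQ$, Taylor's formula undoes these
deformations. Over $\ZZ$ they carry arithmetic information, and they appear
to depend on the framing: the formula above is not even invariant under
translation of a coordinate.

Scholze~\cite{Scholze} conjectured that this dependence is only apparent,
both for the $q$-de Rham complex and for the category of $q$-connections.
For the complex, Bhatt and Scholze~\cite[\S16]{BS} proved this $p$-adically
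by means of the $q$-crystalline site; see Wagner~\cite{Wagner} for the
global statement and Pridham~\cite{Pridham} for an approach through
$\lambda$-rings. For the category, $p$-adic results were obtained by
Chatzistamatiou~\cite{Ch}, by Gros, Le Stum, and Quir\'os~\cite{GLQ}, and by
Morrow and Tsuji~\cite{MT}. The strongest global result known to us is that
of Chatzistamatiou. He expresses the $p$-adic equivalences by bimodules of
differential operators and patches these to obtain an equivalence over
$\ZZ[\frac12][[q-1]]$. His bimodule at the prime $2$ in general contains no
suitable global operator, and the problem over $\ZZ$ was left open there,
already for the framings $x$ and $x-1$ of $\ZZ[x]$.

In this paper, we decide the problem over $\ZZ$ both for categories and for
tensor categories, and the two answers differ. For any two framings $x$ and
$y$ of any $R$, we construct an explicit equivalence
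$\Conn(R,y)\rightarrow\Conn(R,x)$ which is the identity at $q=1$ and
preserves cohomology (Theorem~\ref{convert} and its corollaries). On the
other hand, for $R=\ZZ[x]$ and $y=x-1$, no functor which is the identity at
$q=1$ preserves tensor products (Theorem~\ref{notensor}). Thus the tensor
category of $q$-connections does depend on coordinates. The failure at $2$
is not a defect of one construction: no coordinate-free ringed site or stack
can have the $q$-connections over $\ZZ$ as its vector bundles.

Our method resembles that of Shepler and Witherspoon~\cite{SW}. They compare the
bar and Koszul resolutions of a polynomial ring by one explicit map, which
depends on a basis and turns a form into a product of quantum partial
derivatives, and they derive all further comparisons from that map. We use
quantum derivatives twice. First, we define a single converter operator by
substituting quantum derivatives into an explicit symbol, and obtain from it
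the equivalences of categories and of complexes. Second, we expand the
bilinear cochain attached to a hypothetical tensor functor in products of
quantum derivatives, and find an obstruction in the coefficients. The idea
of patching $p$-adic operators into a global bimodule is
Chatzistamatiou's, although our local operators are defined differently.
Our use of Witt vectors was suggested by the work of Drinfeld~\cite{Drinfeld}
and of Bhatt and Lurie~\cite{BL} on prismatization. The proofs below do not
rely on prismatic theory.

In Section~\ref{prelim}, we fix notation and recall $q$-connections and Witt
vectors. We define the converter $\ta$ in Section~\ref{converter} and show in
Section~\ref{framing} that it changes framings. In Section~\ref{tensor}, we
turn to tensor products. One computation with Witt vectors is deferred to
the appendix.

One question is not addressed here. We do not claim that our equivalences
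satisfy a cocycle condition for three framings, and we do not decide whether
some other choice does when tensor products are disregarded.
Throughout, we write $h=q-1$, $\Lambda=\ZZ[[h]]$, and
$[n]_q=1+q+\cdots+q^{n-1}$.

\section{Preliminary material}\label{prelim}

In this section, $R$ is a nonzero smooth $\ZZ$-algebra with a {\bf framing}
$x$, that is, an \'etale map $\ZZ[x_1,\ldots,x_d]\rightarrow R$.
Set $R_\QQ=R\ot\QQ$. The operators $\del_i^n/n!$, where
$\del_i=\del/\del x_i$, extend to $R$. Define commuting operators on $R[[h]]$
by
\begin{equation}\label{qpd}
\nabla_{x_i}=\sum_{n\geq1}(hx_i)^{n-1}\frac{\del_i^n}{n!}\ ,
\qquad \gamma_{x_i}=1+hx_i\nabla_{x_i}\ .
\end{equation}
Then $\gamma_{x_i}$ is a $\Lambda$-algebra automorphism which multiplies $x_i$
by $q$ and fixes the other coordinates.

\begin{defn}
A {\bf $q$-connection} is an $h$-adically complete $R[[h]]$-module $M$ with
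commuting $\Lambda$-linear operators $\nabla_{x_1},\ldots,\nabla_{x_d}$ such that
$$
\nabla_{x_i}(fm)=\gamma_{x_i}(f)\,\nabla_{x_i}(m)+\nabla_{x_i}(f)\,m
\qquad (f\in R[[h]],\ m\in M).
$$
Let $\Conn(R,x)$ be the category of $q$-connections that are finitely
generated and projective over $R[[h]]$.
\end{defn}

On any $q$-connection, $\gamma_{x_i}=1+hx_i\nabla_{x_i}$ is a semilinear
automorphism, and $M/hM$ is a module with flat connection. The {\bf tensor
product} in $\Conn(R,x)$ is taken over $R[[h]]$, with each $\gamma_{x_i}$
acting diagonally. Thus $\nabla_{x_i}$ acts by
$\nabla_{x_i}\ot1+1\ot\nabla_{x_i}+hx_i\,\nabla_{x_i}\ot\nabla_{x_i}$.

Let $D=\bigoplus_\alpha R\,\del^\alpha$ be the ring generated by $R$ and its
derivations, let $D_\QQ=D\ot\QQ$, and let $\cD=D_\QQ[[h]]$. These rings do not
depend on the framing. As $\nabla_{x_i}\equiv\del_i$ modulo $h$, every
element of $\cD$ is uniquely a sum $\sum_\alpha f_\alpha\nabla_x^\alpha$ with
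$f_\alpha\in R_\QQ[[h]]$ tending to zero $h$-adically. The sums with all
$f_\alpha$ in $R[[h]]$ form a closed subring $\cA_x$ with
$$
\cA_x\cap h\cD=h\cA_x\qquad\text{and}\qquad \cA_x/h\cA_x=D\ .
$$
A $q$-connection is the same as a complete $\cA_x$-module. It lies in
$\Conn(R,x)$ exactly when $h$ acts injectively and $M/hM$ is finitely
generated and projective over $R$.

\subsection*{Witt vectors}
Fix a prime $p$. Let $W(B)$ be the ring of $p$-typical Witt vectors
$b=(b_0,b_1,\ldots)$ of a ring $B$, with Verschiebung $V$, Teichm\"uller
elements $[z]$, and ghost homomorphisms
$\gh_n(b)=\sum_{j\leq n}p^jb_j^{p^{n-j}}$. We use the following standard
facts (see Hazewinkel~\cite{Haz}). The ring $W(B)$ is complete for the
filtration by the ideals $V^nW(B)$, and $b\mapsto b_n$ is additive on
$V^nW(B)$. The vectors with components in an ideal $I$ form an ideal $W(I)$.
The vector $[z]b$ has components $z^{p^j}b_j$. If $B$ is $p$-torsion free and
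$\phi$ is an endomorphism of $B$ lifting Frobenius, then by Dwork's lemma
each $c$ in $B$ determines a Witt vector $\lambda(c)$ with
\begin{equation}\label{dwork}
\gh_n(\lambda(c))=\phi^n(c)\qquad\text{for all } n\geq 0 .
\end{equation}
Finally, the Artin--Hasse series $\mathrm{AH}(T)=\exp(\sum_jT^{p^j}/p^j)$ has
coefficients in $\ZZ_{(p)}$, and as formal series,
\begin{equation}\label{AH}
\exp\Bigl(\sum_{j\geq0}\frac{\gh_j(b)}{p^j}\Bigr)=\prod_{j\geq0}\mathrm{AH}(b_j)\ .
\end{equation}

\section{Quantum exponentials and a converter operator}\label{converter}

In this section, we fix two framings $x$ and $y$ of $R$. We describe
operators by their effect on the quantum exponential for $y$, and then
correct that exponential, one prime at a time, until it is integral for $x$.

Introduce variables $t_1,\ldots,t_d$, and set
$$
\cS=R[t][[h]]\ ,\qquad \cS_\QQ=R_\QQ[t][[h]]\ .
$$
The {\bf symbol} of $Z=\sum f_\alpha\nabla_y^\alpha$ is
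$\sum f_\alpha t^\alpha$. Taking symbols is a bijection from $\cD$ to
$\cS_\QQ$. Put
$$
\pi_n=\sum_{i=1}^d(y_it_i)^n\ ,\qquad
\kappa_n=\frac{(1-q)^n}{n(1-q^n)}\ \in\ h^{n-1}\QQ[[h]]\ .
$$
By Euler's identity, the {\bf quantum exponential} is
$$
e\ =\ \prod_{i=1}^d\ \sum_{n\geq0}\frac{(y_it_i)^n}{[1]_q\cdots[n]_q}
\ =\ \exp\Bigl(\sum_{n\geq1}\kappa_n\pi_n\Bigr)\ \in\ R_\QQ[[t,h]]\ .
$$
It satisfies $\nabla_{y_i}e=t_ie$ and $\nabla_{t_i}e=y_ie$. Hence $Z(e)$ is
the symbol of $Z$ multiplied by $e$.

For a prime $p$, let $R_p$ be the $p$-adic completion of $R$, and let
$\cS_p=R_p[t][[h]]$. Since the framing $x$ is \'etale, $\cS_p$ has a unique
continuous Frobenius lift $\phi$ which preserves $R_p$ and raises $q$ and all
$x_i$ and $t_i$ to their $p$-th powers. It commutes with every
$\gamma_{x_i}$ and $\gamma_{t_i}$: the two composites agree on $q$, $x$, $t$
and modulo $(p,h)$, and so they agree by \'etaleness. For $n=mp^j$ with $m$
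prime to $p$, set $\pi_{n,p}=\phi^j(\pi_m)$, and define
\begin{equation}\label{sp}
s_p=\exp\Bigl(\sum_{n\geq1}\kappa_n(\pi_{n,p}-\pi_n)\Bigr)
\ \in\ 1+h^{p-1}R_p[\tfrac1p][t][[h]]\ .
\end{equation}
(Only multiples $n$ of $p$ contribute to the sum.)

\begin{lemma}\label{patch}
There is an element $s$ of $1+h\cS_\QQ$, equal to $1$ at $t=0$, such that
$s/s_p$ lies in $\cS_p$ for every prime $p$. It is unique up to a factor in
$1+h\cS$.
\end{lemma}

\begin{proof}
We use the isomorphism $R_\QQ/R\cong\bigoplus_pR_p[\frac1p]/R_p$, which gives
uniqueness at once. Suppose $s$ has the required integrality modulo $h^n$;
for $n=1$ take $s=1$. For each $p$, write
$s/s_p\equiv v_p(1+h^nr_p)$ modulo $h^{n+1}$, with $v_p\in1+h\cS_p$ and
$r_p\in R_p[\frac1p][t]$. For almost all $p$, we have $s_p\equiv1$ and $s$ is
$p$-integral modulo $h^{n+1}$, so $r_p$ lies in $R_p[t]$. Choose $r$ in
$R_\QQ[t]$ congruent to $r_p$ modulo $R_p[t]$ for all $p$, and multiply $s$ by
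$1-h^nr$. This process converges. Each $s_p$ is $1$ at $t=0$, so the value of
$s$ at $t=0$ lies in $1+hR[[h]]$, and we divide by that value.
\end{proof}

\begin{defn}\label{defconverter}
The {\bf converter} from $y$ to $x$ is the operator $\ta$ in $1+h\cD$ obtained
from $s$ by substituting the quantum derivative $\nabla_{y_i}$ for each $t_i$.
That is, $\ta$ has symbol $s$. We write $E=\ta(e)=se$.
\end{defn}

\begin{example}\label{line}
Let $R=\ZZ[x]$ and $y=x-1$. For $p=2$ we have $\phi(y)-y^2=2y$ and
$\kappa_2\equiv-h/4$ modulo $h^2$. For odd $p$ we have $s_p\equiv1$ modulo
$h^2$. So we may take
$$
\ta\equiv1-\tfrac h2\,y\,\del^2 \pmod{h^2}.
$$
Note that $\ta$ lies in neither $\cA_x$ nor $\cA_y$.
\end{example}

The next proposition is the reason for the choice of $s_p$.

\begin{prop}\label{integral}
If $z$ is any of the variables $x_i$ or $t_i$, then $\nabla_zE\in\cS E$.
\end{prop}

\begin{proof}
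The element $E$ lies in $\exp(\pi_1)(1+h\cS_\QQ)$, so~(\ref{qpd}) shows that
$\nabla_zE/E$ lies in $\cS_\QQ$. We need only check that it lies in $\cS_p$
for each $p$. By Lemma~\ref{patch} and the Leibniz rule, we may replace $E$
by
$$
E_p=s_pe=\exp\Bigl(\sum_{n\geq1}\kappa_n\pi_{n,p}\Bigr).
$$
For $m$ prime to $p$, the element $m[m]_q$ is a unit of $\ZZ_p[[h]]$, so
$G_m=\nabla_z(\pi_m)/(m[m]_q)$ lies in $\cS_p$. For $n=mp^j$,
$$
(\gamma_z-1)\,\pi_{n,p}=\phi^j\bigl(m(q^m-1)zG_m\bigr)
=m(q^n-1)\,z^{p^j}\phi^j(G_m)\ .
$$
Let $b(m)$ be the Witt vector $[(1-q)^mz]\,\lambda(G_m)$ over $\cS_p$;
see~(\ref{dwork}). Then
$\kappa_n(\gamma_z-1)\pi_{n,p}=-\gh_j(b(m))/p^j$, and by~(\ref{AH}),
$$
\frac{\gamma_zE_p}{E_p}=\prod_{p\nmid m}\ \prod_{j\geq0}\mathrm{AH}\bigl(b(m)_j\bigr)^{-1}.
$$
Each component $b(m)_j$ lies in $h^{mp^j}z\,\cS_p$. So the product converges
to an element of $1+hz\cS_p$. Since $\gamma_z=1+hz\nabla_z$ and $hz$ is not a
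zero divisor, $\nabla_zE_p/E_p$ lies in $\cS_p$.
\end{proof}

\section{Change of framing}\label{framing}

We now show that $\ta$ carries one ring of quantum differential operators
onto the other. The statements about categories and complexes all follow
from this one fact. We keep the notation of Section~\ref{converter}, and no
prime is inverted.

\begin{thm}\label{convert}
For any two framings $x$ and $y$ of a smooth $\ZZ$-algebra $R$,
$$
\ta\,\cA_y\,\ta^{-1}=\cA_x\ .
$$
Thus $\cA_y$ and $\cA_x$ are isomorphic $\Lambda$-algebras, by an isomorphism
which reduces to the identity of $D$ modulo $h$.
\end{thm}

\begin{proof}
Let $\cM=\{Z\in\cD: Z(e)\in\cS E\}$, the set of operators with symbol in
$\cS s$. By Proposition~\ref{integral}, $\cS E$ is stable under all
$\nabla_{x_i}$ and $\nabla_{t_i}$. Hence $\cM$ is a left $\cA_x$-module
containing $\ta$. As $s\equiv1$ modulo $h$, we have $\cM\cap h\cD=h\cM$ and
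$\cM/h\cM=D$. By completeness, $\cM=\cA_x\ta$. Elements of $\cD$ commute with
$t_i$ and $\nabla_{t_i}$, so
$$
(\ta\nabla_{y_i})(e)=t_iE\qquad\text{and}\qquad(\ta y_i)(e)=\nabla_{t_i}E\ .
$$
Both lie in $\cS E$. Therefore $\ta\nabla_{y_i}\ta^{-1}$ and $\ta y_i\ta^{-1}$
lie in $\cA_x$.

We next show by induction on $n$ that $\ta R\ta^{-1}\subset\cA_x+h^n\cD$. This
is clear for $n=1$. If it holds for $n$, then $r\mapsto\ta r\ta^{-1}$ induces a
derivation of $R$ with values in the bimodule
$$
(\cA_x+h^n\cD)/(\cA_x+h^{n+1}\cD)\cong D_\QQ/D\ ,
$$
and this derivation vanishes on each $y_i$. It corresponds to an
$R\ot R$-linear map $J\rightarrow D_\QQ/D$, where $J$ is the kernel of
multiplication $R\ot R\rightarrow R$. The ideal $J$ is finitely generated, and
each element of $D_\QQ$ is annihilated by a power of $J$. So the map vanishes
on some $J^k$. It also vanishes on the elements $y_i\ot1-1\ot y_i$. These
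generate $J/J^2=\Omega^1_R$, and hence $J/J^k$. The derivation is thus zero,
which completes the induction.

Since $\cA_x$ is closed, $\ta\cA_y\ta^{-1}\subset\cA_x$. Both rings reduce to
$D$ modulo $h$, so they are equal.
\end{proof}

\begin{cor}\label{equivalence}
The functor $\cM\ot_{\cA_y}-$ is a $\Lambda$-linear equivalence between the
categories of $q$-connections for $y$ and for $x$, and restricts to an
equivalence
$$
\Conn(R,y)\longrightarrow\Conn(R,x)\ .
$$
It reduces to the identity modulo $h$ and preserves the trivial object
$R[[h]]$. It depends only on the two framings, it commutes with \'etale base
change $R\rightarrow R'$, and it is the identity when $x=y$.
\end{cor}

\begin{proof}
By Theorem~\ref{convert}, $\cM=\cA_x\ta=\ta\cA_y$. So the functor transports
module structures along conjugation by $\ta$. It preserves the underlying
$\Lambda$-module of $M$ and the connection $M/hM$, and hence preserves finite
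projectivity. Since $\ta(1)=1$, the operator $\ta$ maps
$\cA_y\cdot1=R[[h]]$ isomorphically onto $\cA_x\cdot1=R[[h]]$.
By Lemma~\ref{patch}, $\cM$ does not depend on the choice of $s$. An element
$s$ for $R$ also serves for $R'$, and every $s_p$ is $1$ when $x=y$.
\end{proof}

\begin{cor}
Corresponding $q$-connections for $x$ and $y$ have homotopy equivalent
$q$-de Rham complexes over $\Lambda$.
\end{cor}

\begin{proof}
The Koszul complex on $\cA_x$ for right multiplication by the $\nabla_{x_i}$ is
a free resolution of $R[[h]]$, since modulo $h$ it is the Spencer resolution
of $R$. Applying $\Hom_{\cA_x}(-,M)$ to it gives the $q$-de Rham complex of $M$.
Conjugation by $\ta$ turns the Koszul complex for $y$ into a second free
resolution of the same module, and the Comparison Theorem applies.
\end{proof}

\begin{remark}
In Example~\ref{line}, one can also write down an isomorphism
$\cA_y\rightarrow\cA_x$ in closed form. The assignment
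$$
\nabla_y\mapsto\nabla_x\ ,\qquad y\mapsto(x-1)(1+h\nabla_x)^{-1}
$$
respects the defining relation $\nabla_y\,y-q\,y\nabla_y=1$ and is the identity
modulo $h$.
\end{remark}

\section{Tensor products}\label{tensor}

For the rest of the paper, we take
$$
R=\ZZ[x]\ ,\qquad y=x-1\ ,\qquad \cO=R[[h]]\ ,\qquad \nabla=\nabla_y\ ,
$$
and we write $R_{(2)}=\ZZ_{(2)}[x]$. We show that neither the equivalence of
Corollary~\ref{equivalence} nor any substitute preserves tensor products.

\begin{defn}\label{comparison}
A {\bf tensor comparison} is a $\Lambda$-linear functor
$$\Theta:\Conn(R,y)\rightarrow\Conn(R,x)$$
together with natural isomorphisms of connections
$\Theta(M)/h\Theta(M)\cong M/hM$, and natural isomorphisms
$\Theta(M)\ot\Theta(M')\cong\Theta(M\ot M')$ which thereby reduce to the
identity modulo $h$.
\end{defn}

We do not ask that $\Theta$ be an equivalence, or that it respect
associativity or symmetry.

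\begin{thm}\label{notensor}
There is no tensor comparison. In particular, $\Conn(R,x)$ and
$\Conn(R,x-1)$ are not equivalent as tensor categories deforming the category
of vector bundles with connection on $\mathbb{A}^1_\ZZ$.
\end{thm}

Suppose that $\Theta$ is a tensor comparison. We shall attach to $\Theta$ a
sequence of polynomials $c_0,c_1,\ldots$ in $\FF_2[x]$ and establish two
incompatible properties of this sequence.

We identify $\Theta(M\ot M')$ with $\Theta(M)\ot\Theta(M')$. In particular,
the module $\Theta(\cO)$ is free of rank one and has a multiplication. After
rescaling, it has a generator $\iota$ lifting $1$ with $\iota\cdot\iota=\iota$.
Then $\gamma_x(\iota)$ is also an idempotent generator, so it equals $\iota$.
We may therefore identify $\Theta(\cO)$ with $\cO$, together with its
multiplication and its operator $\nabla_x$.

\subsection*{Expansion in quantum derivatives}
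Let $A=\ZZ[q][y]$, whose $h$-adic completion is $\cO$. Let
$\cB=\bigoplus_kA\nabla^k$ be the ring generated by $A$ and $\nabla$. Call a
$\cB$-module {\bf polynomial} if it is free of finite rank over $A$.
Polynomial modules are closed under $\ot_A$. Each polynomial module $M$ gives
an object $\cO\ot_AM$ of $\Conn(R,y)$, and we denote the image of that object
by $\Theta M$.

If $P=\nabla^r+\cdots$ is a monic element of $\cB$, then $\cB/\cB P$ is
polynomial, with basis $1,\nabla,\ldots,\nabla^{r-1}$. As $A$ is Noetherian,
every element of a polynomial module is annihilated by some monic $P$.
Applying this to $(1,1)$ in $\cB/\cB P\oplus\cB/\cB P'$ shows that two monic
elements have a common monic left multiple. Since $\cB$ is countable, there
are monic elements $P_1,P_2,\ldots$ with
$$
\cB P_{n+1}\subset\cB P_n\subset\cB\nabla^n
$$
such that each element of a polynomial module is annihilated by some $P_n$.
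Let $N_n=\cB/\cB P_n$, with generator $1_n$.

\begin{lemma}\label{lift}
There are $\ZZ[q]$-linear maps $u:M\rightarrow\Theta M$, natural in the
polynomial module $M$, which reduce to the identity modulo $h$.
\end{lemma}

\begin{proof}
The maps $\Theta N_{n+1}\rightarrow\Theta N_n$ are surjective, as they are
surjective modulo $h$. So we may choose compatible lifts $\tilde1_n$ in
$\Theta N_n$ of the generators $1_n$. Given $m$ in $M$, take $n$ with $P_nm=0$,
and let $f_m:N_n\rightarrow M$ send $1_n$ to $m$. Set
$u(m)=\Theta(f_m)(\tilde1_n)$. This is independent of $n$, linear, and natural.
\end{proof}

\begin{lemma}\label{expand}
Let $Z:M\times M'\rightarrow\Theta M\ot\Theta M'$ be a family of maps, natural
in the polynomial modules $M$ and $M'$. There are elements $f_{jk}$ of $\cO$
such that for all $m\in M$, $m'\in M'$, and all sufficiently large $n$,
$$
Z(m,m')\ \equiv\ \sum_{j,k<n}f_{jk}\ u(\nabla^jm)\ot u(\nabla^km')
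$$
modulo the $\cO$-span of the elements $u(\nabla^jm)\ot u(\nabla^km')$ with
$\max(j,k)\geq n$. The analogous statement holds for natural maps
$M\rightarrow\Theta M$.
\end{lemma}

\begin{proof}
The elements $u(\nabla^k1_n)$ with $k<\deg P_n$ form an $\cO$-basis of
$\Theta N_n$, because they form a basis modulo $h$. Expand $Z(1_n,1_n)$ in the
resulting basis of $\Theta N_n\ot\Theta N_n$, with coefficients $f_{jk}^n$. For
$l\leq n$, apply the map $N_n\rightarrow\cB/\cB\nabla^l$. We find that the
$f_{jk}^n$ with $j,k<l$ are the coefficients of $Z(1,1)$ for the module
$\cB/\cB\nabla^l$, and hence do not depend on $n$. Call them $f_{jk}$. Now take
$n$ with $P_nm=0$ and $P_nm'=0$, and use naturality for $f_m$ and $f_{m'}$.
The proof in one variable is the same.
\end{proof}

When $M=M'=A$, every element is annihilated by a power of $\nabla$, so the
expansion is an equality with finitely many nonzero terms. In this case
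$u:A\rightarrow\cO$ is a power series in $h$ whose coefficients are additive
endomorphisms of $R$. We write
\begin{equation}\label{U}
u=1+hU+\cdots\ ,\qquad U=\sum_{k\geq0}U_k\,\del^k\ ,\qquad U_k\in\QQ[x]\ ,
\end{equation}
as one may for any endomorphism $U$ of $\QQ[x]$. Note that $U_0=U(1)$ and
$U_1=U(x)-xU(1)$ lie in $R$.

Apply Lemma~\ref{expand} to the cochain
\begin{equation}\label{cochain}
Z(m,m')=h^{-1}\bigl(u(m\ot m')-u(m)\ot u(m')\bigr),
\end{equation}
and let $\bar f_{jk}\in R$ be its coefficients modulo $h$. Taking $M=M'=A$ gives
$$
U(gg')-U(g)\,g'-g\,U(g')=\sum_{j,k}\bar f_{jk}\,\del^j(g)\,\del^k(g')
\qquad(g,g'\in R).
$$
By the Leibniz rule, $\bar f_{00}=-U_0$, and for $j,k\geq1$,
\begin{equation}\label{binomial}
\bar f_{j0}=\bar f_{0k}=0\ ,\qquad \bar f_{jk}=\binom{j+k}{j}U_{j+k}\ \in R\ .
\end{equation}
For $n\geq2$, the greatest common divisor of the numbers $\binom nj$ with
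$0<j<n$ is $2$ if $n$ is a power of $2$, and is odd otherwise. Hence $U_n$ lies
in $R_{(2)}$ unless $n=2^{i+1}$ for some $i\geq0$, in which case $2U_n$ lies in
$R$.

\begin{defn}
For $i\geq0$, let $c_i\in\FF_2[x]$ be the reduction of $2\,U_{2^{i+1}}$ modulo $2$.
\end{defn}

\subsection*{Two constraints}
The first constraint comes from $q$-connections of rank one.

\begin{prop}\label{polynomial}
For every $n\geq1$, the series $\sum_{i\geq0}c_i\,x^{2^{i+1}n}$ in
$\FF_2[[x]]$ is a polynomial.
\end{prop}

\begin{proof}
The additive map $a\mapsto a^2+\del a$ from $\FF_2[x]$ to $\FF_2[x^2]$ sends
$x^k$ to $x^{2k}$ plus terms of lower degree, so it is surjective. Choose $a$
in $R$ with $a^2+\del a\equiv x^{2n}$ modulo $2$. Let $L$ be the polynomial
module with basis $\ell$ and $\nabla\ell=a\ell$. Modulo $(2,h)$, the operator
$\nabla^2$ acts on $L$ as multiplication by $x^{2n}$. Thus
$\nabla^k\ell\equiv a_k\ell$, where $a_{2k}=x^{2nk}$ and $a_{2k+1}=ax^{2nk}$.

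For the cochain~(\ref{cochain}), the element $Z(\ell,\ell)$ reduces modulo
$(2,h)$ to $g\,\ell\ot\ell$ for some polynomial $g$. Since the $a_k$ tend to
zero $x$-adically, Lemma~\ref{expand} gives
$g=\sum_{j,k}\bar f_{jk}a_ja_k$ in $\FF_2[[x]]$. By~(\ref{binomial}), we have
$\bar f_{jk}=\bar f_{kj}$, so the terms with $j\neq k$ cancel. For $j\geq1$, the
coefficient $\bar f_{jj}=\binom{2j}{j}U_{2j}$ reduces to $c_i$ if $j=2^i$, and
to zero otherwise. Therefore
$$
g=U_0+c_0a^2+\sum_{i\geq1}c_i\,x^{2^{i+1}n}\ .\qedhere
$$
\end{proof}

The second constraint uses only $q$-connections on which $\nabla$ is locally
nilpotent. It reflects the congruence
$(x-1)^{2^{i+1}}\equiv x^{2^{i+1}}+2x^{2^i}+1$ modulo $4$.

\begin{prop}\label{congruence}
For every $i\geq0$, we have $c_i\in x^{2^i}+\FF_2[x^{2^{i+1}}]$.
\end{prop}

The proof is a computation with Witt vectors, which we give in the appendix.

\begin{proof}[Proof of Theorem~\ref{notensor}]
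By Proposition~\ref{congruence}, we may write $c_i=(x+v_i^2)^{2^i}$ with $v_i$ in
$\FF_2[x]$. For $n\geq1$ and $j\geq0$, set
$$
S_j(n)=\sum_{i\geq j}\bigl((x+v_i^2)\,x^{2n}\bigr)^{2^{i-j}}\ \in\ \FF_2[[x]]\ .
$$
Then $S_0(n)$ is a polynomial by Proposition~\ref{polynomial}, and
$$
S_j(n)=x^{2n+1}+\bigl(v_jx^n+S_{j+1}(n)\bigr)^2 .
$$
A series in $\FF_2[[x]]$ whose square is a polynomial is itself a polynomial.
So every $S_j(n)$ is a polynomial. Its only monomial of odd degree is
$x^{2n+1}$, and
\begin{equation}\label{degree}
\deg\bigl(v_jx^n+S_{j+1}(n)\bigr)\ \leq\ \tfrac12\deg S_j(n)\ .
\end{equation}

We first bound the degrees of the $v_j$. Let
$d_j=\max\{\deg S_j(1),\deg S_j(2)\}$. Suppose $x^k$ occurs in $v_j$, and choose
$n\in\{1,2\}$ so that $k+n$ is odd. Either $k+n=2n+1$, and then $k\leq3$, or
$x^{k+n}$ occurs in $v_jx^n+S_{j+1}(n)$, and then $k\leq d_j/2$. Hence
$\deg v_j\leq\max\{d_j/2,3\}$. By~(\ref{degree}), it follows that
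$d_{j+1}\leq\max\{d_j/2,3\}+2$. So the $d_j$ are bounded, and there is an
integer $K$ with $\deg v_j\leq K$ for all $j$.

Now fix $n>K$. Then $\deg S_{j+1}(n)\geq2n+1>\deg(v_jx^n)$, and~(\ref{degree})
becomes $\deg S_{j+1}(n)\leq\frac12\deg S_j(n)$ for all $j$. This is impossible,
since all these degrees are at least $2n+1$.
\end{proof}

Sheaves on a ringed site or stack have a tensor product which involves no
coordinates. We thus obtain the following.

\begin{cor}
There is no ringed site or stack over $\Lambda$ whose tensor category of vector
bundles is equivalent to both $\Conn(R,x)$ and $\Conn(R,x-1)$, by
$\Lambda$-linear tensor equivalences that agree modulo $h$.
\end{cor}

\begin{remark}
Theorem~\ref{notensor} also applies to the categories of all complete
$q$-connections. Indeed, a $\Lambda$-linear equivalence which is the identity
modulo $h$ preserves the finite projective objects, by their description in
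Section~\ref{prelim}. Moreover, a tensor product is the restriction of an
external product to the diagonal. So no system of equivalences over $\ZZ$
deforming the identity can commute both with external products and with
restriction to the diagonal.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{congruence}}

We keep the notation of Section~\ref{tensor}, and all Witt vectors are
$2$-typical. We first build from $u$ a deformation $\cP$ of a divided power
algebra. We then solve a quantum difference equation in $W(\cP)$, and read off
$c_n$ from the first order term of the solution.

\subsection*{A ring of quantum Taylor series}
Let $\cQ=\QQ[x][[h]]$ and $\cQ'=\QQ[x,z][[h]]$, where $z$ is a second copy of the
coordinate $y$. Let $\ev:\cQ'\rightarrow\cQ$ be the homomorphism setting $z=y$.
We write $F=F^{(0)}+hF^{(1)}+\cdots$ for expansions in $h$. Extend $u$ to a
$\QQ[[h]]$-linear operator on $\cQ$. For $k\geq0$, define a continuous
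$\cQ$-linear map $T_k:\cQ'\rightarrow\cQ$ by
$$
T_k\bigl(f(x)\,g(z)\bigr)=f\cdot u\bigl(\nabla^kg(y)\bigr).
$$
Modulo $h$, we have $T_k(F)=\ev(\del_z^kF)$. By Taylor's formula and
completeness, $F\mapsto(T_k(F))_{k\geq0}$ is a bijection from $\cQ'$ onto the set
of sequences in $\cQ$ that tend to zero $h$-adically. Set
$$
\cP=\{F\in\cQ' : T_k(F)\in\cO\text{ for all }k\}\ .
$$
Then $\cP\cap h\cQ'=h\cP$, and
$$
\cP/h\cP=\bigoplus_{k\geq0}R\,\ep^{[k]}\ ,\qquad\text{where }
\ep=z-y\text{ and }\ep^{[k]}=\ep^k/k!\ .
$$
Extend $\gamma=\gamma_x$ to $\cQ'$ by fixing $z$. Let
$\sigma=1+hz\nabla_z$ be the automorphism of $\cQ'$ which fixes $x$ and
multiplies $z$ by $q$. Its fixed ring is $\cQ$.

\begin{lemma}\label{ring}
The set $\cP$ is a subring of $\cQ'$ containing $z$, and $\cP\cap\cQ=\cO$.
Moreover, $\nabla_z(\cP)=\cP$ and $\gamma(\cP)\subset\cP$.
\end{lemma}

\begin{proof}
The set $\cP$ is an $\cO$-module, and it contains $\ZZ[z]$ because
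$u(A)\subset\cO$. For $f$ in $\cQ$ we have $T_0(f)=f\,u(1)$, and $u(1)$ is a unit
of $\cO$. Thus $\cP\cap\cQ=\cO$. Since $T_k(\nabla_zF)=T_{k+1}(F)$, the operator
$\nabla_z$ maps $\cP$ onto $\cP$.

Fix $k$. Apply Lemma~\ref{expand} to the natural maps
$(m,m')\mapsto u(\nabla^k(m\ot m'))$ and $m\mapsto\gamma_x^{-1}u(\nabla^km)$, and
then take $M=M'=A$. We obtain $f_{ij}$ and $f_i$ in $\cO$ such that for all
$g,g'$ in $A$,
$$
u\nabla^k(gg')=\sum_{i,j}f_{ij}\ u\nabla^i(g)\ u\nabla^j(g')\ ,\qquad
u\nabla^k(g)=\gamma\Bigl(\sum_if_i\ u\nabla^i(g)\Bigr).
$$
By linearity and continuity, for all $F,F'$ in $\cQ'$,
$$
T_k(FF')=\sum_{i,j}f_{ij}\,T_i(F)\,T_j(F')\ ,\qquad
T_k(\gamma F)=\gamma\Bigl(\sum_if_i\,T_i(F)\Bigr).
$$
Hence $\cP$ is closed under products and under $\gamma$.
\end{proof}

\subsection*{A difference equation in Witt vectors}
Let $\xi=1+[q]$ in $W(\Lambda)$, with ghost components $\xi_n=1+q^{2^n}$. Set
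$\cO_n=\ZZ[x^{2^{n+1}}][[h]]$, and call $w$ in $W(\cO)$ {\bf sparse} if
$\gh_n(w)\in\cO_n$ for all $n$.

\begin{lemma}\label{solve}
There are $b$ in $W(\cP)$ and a sparse $w$ in $W(\cO)$ with $[z^2]=w+\xi b$.
\end{lemma}

\begin{proof}
The automorphism $\sigma$ of $\cP$ is the identity modulo the ideal $hz\cP$, so
$\sigma-1$ maps $W(\cP)$ into $W(hz\cP)$. This map is surjective. Indeed, suppose
$v$ in $W(hz\cP)$ lies in $V^nW(\cP)$, with $v_n=hzF$. Choose $G$ in $\cP$ with
$\nabla_zG=F$. Then $v-(\sigma-1)V^n[G]$ lies in $V^{n+1}W(\cP)$ and in
$W(hz\cP)$, and we iterate.

The vector $([q]-1)[z^2]$ lies in $W(hz\cP)$, so it equals $(\sigma-1)b$ for some
$b$. Put $w=[z^2]-\xi b$. Then
$$
(\sigma-1)w=([q]^2-1)[z^2]-\xi\,([q]-1)[z^2]=0\ ,
$$
so $w$ lies in $W(\cO)$. Since $\gamma$ fixes $z$ and $q$, we have
$(\gamma-1)\gh_n(w)=-\xi_n(\gamma-1)\gh_n(b)$. The element $(\gamma-1)\gh_n(b)$
lies in $\cP$, and it lies in $\cQ$ because $\xi_n$ is a unit of $\cQ$. Thus
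\begin{equation}\label{invariant}
(\gamma-1)\gh_n(w)\in\xi_n\cO\qquad\text{for all } n\ .
\end{equation}

It now suffices to show that every $w$ in $W(\cO)$
satisfying~(\ref{invariant}) is the sum of a sparse vector and an element of
$\xi W(\cO)$, as the latter can be absorbed into $\xi b$. Note that sparse
vectors and multiples of $\xi$ satisfy~(\ref{invariant}), since $\xi_n$ divides
$q^{2^{n+1}}-1$.

Suppose $w$ satisfies~(\ref{invariant}) and lies in $V^nW(\cO)$. Write
$w_n=\sum_k\alpha_kx^k$ with $\alpha_k\in\Lambda$. Then $\gh_n(w)=2^nw_n$, so
$2^n(q^k-1)\alpha_k\in\xi_n\Lambda$ for all $k$. The ring $\Lambda/\xi_n\Lambda$
is the domain $\ZZ_2[\zeta]$, in which $q=\zeta$ is a primitive $2^{n+1}$-th root
of unity. Hence $\xi_n$ divides $\alpha_k$ unless $2^{n+1}$ divides $k$, and so
$w_n=g+\xi_ng'$ with $g\in\cO_n$ and $g'\in\cO$.

Form $\lambda(g)$ as in~(\ref{dwork}), using the Frobenius lift $\phi$ of $\cO$
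with $\phi(x)=x^2$ and $\phi(q)=q^2$. The nonzero ghost components of
$V^n\lambda(g)$ are $\gh_{n+j}=2^n\phi^j(g)\in\cO_{n+j}$, so this vector is sparse.
The difference
$$
w-V^n\lambda(g)-\xi\,V^n[g']
$$
lies in $V^{n+1}W(\cO)$ and again satisfies~(\ref{invariant}). Iterating and
summing proves the claim.
\end{proof}

\subsection*{The first order term}
Fix $b$ and $w$ as in Lemma~\ref{solve}. For each $n$, write $m=2^{n+1}$. Then
\begin{equation}\label{ghostb}
\gh_n(b)=\frac{z^m-\gh_n(w)}{1+q^{2^n}}\ .
\end{equation}
Let $\beta\in W(R)$ be the image of $b$ under the homomorphism
$\cP\rightarrow R$ given by $F\mapsto\ev(F^{(0)})$. Thus
$$
\gh_n(\beta)=\tfrac12\bigl(y^m-\gh_n(w)^{(0)}\bigr).
$$
We have $y^m\equiv x^m+2x^{2^n}+1$ modulo $4$, and $\gh_n(w)^{(0)}$ lies in
$\ZZ[x^m]$. Therefore
\begin{equation}\label{beta}
\gh_n(\beta)\in x^{2^n}+\ZZ[x^m]+2R\ .
\end{equation}

We shall compute the coefficient of $h$ in $\ev(\gh_n(b))$ in two ways.
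First, by~(\ref{ghostb}), it equals
\begin{equation}\label{first}
-2^{n-1}\bigl(2^{-n}\gh_n(w)^{(1)}+\gh_n(\beta)\bigr).
\end{equation}
For any Witt vector $v$ over $\cO$ or $\cP$, the definition of $\gh_n$ gives
\begin{equation}\label{derivative}
\gh_n(v)^{(1)}=2^n\sum_{j\leq n}\bigl(v_j^{(0)}\bigr)^{2^{n-j}-1}\,v_j^{(1)}\ .
\end{equation}
As $w$ is sparse, it follows that $2^{-n}\gh_n(w)^{(1)}$ lies in $\ZZ[x^m]$.

For the second computation, let $I=\bigoplus_{k\geq1}R\,\ep^{[k]}$ and
$I'=I^2+2I$. Define an $R$-linear map
$$
\tau:\cP/h\cP\longrightarrow\QQ[x]/R_{(2)}\ ,\qquad\tau(\ep^{[k]})=U_k\ .
$$
By~(\ref{binomial}) and the remarks surrounding it, $\tau$ vanishes on $I'$ and
on $R\ep$. For $F$ in $\cP$, the coefficient of $h$ in $T_0(F)$ lies in $R$.
By~(\ref{U}), this says that
\begin{equation}\label{tau}
\ev(F^{(1)})\equiv-\tau(F^{(0)})\pmod{R_{(2)}}.
\end{equation}

Put $a=b-\beta$ in $W(\cP)$, and write $\bar a_j=a_j^{(0)}$. By the definition
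of $\beta$, every $\bar a_j$ lies in $I$, which is the kernel of $\ev$ on
$\cP/h\cP$. The ghost components of $\beta$ do not involve $h$. So
by~(\ref{derivative}) and~(\ref{tau}), the coefficient of $h$ in
$\ev(\gh_n(b))$ is
\begin{equation}\label{second}
2^n\ev(a_n^{(1)})\equiv-2^n\,\tau(\bar a_n)\pmod{2^nR_{(2)}}.
\end{equation}

It remains to find $\bar a_n$ modulo $I'$. Modulo $h$, we have
$\gh_n(a)=\frac12(z^m-y^m)$. Dividing by $2^n$ gives
$$
\sum_{l=0}^n\frac{\bar a_{n-l}^{\,2^l}}{2^l}
=\frac{(y+\ep)^m-y^m}{m}
=\sum_{k=1}^m\frac{(m-1)!}{(m-k)!}\,y^{m-k}\ep^{[k]}\ .
$$
The ideal $I$ is closed under divided powers. So the terms on the left with
$l\geq2$ lie in $2I$, as do the terms on the right with $k\geq3$. With the
convention $\bar a_{-1}=0$, we obtain
$$
\bar a_n+\tfrac12\,\bar a_{n-1}^{\,2}\ \equiv\ y^{m-1}\ep+y^{m-2}\ep^{[2]}
\pmod{I'}.
$$
The operation $f\mapsto f^2/2$ on $I$ induces an additive operation on $I/I'$,
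which sends $r\ep^{[2^i]}$ to $r^2\ep^{[2^{i+1}]}$ for $r$ in $R$. By induction on
$n$, it follows that
$$
\bar a_n\equiv y^{m-1}\ep+\ep^{[m]}\pmod{I'}.
$$
Hence $\tau(\bar a_n)=U_m$. Comparing~(\ref{first}) with~(\ref{second}), we find
$$
2U_m\equiv2^{-n}\gh_n(w)^{(1)}+\gh_n(\beta)\pmod{2R_{(2)}}.
$$
The first summand lies in $\ZZ[x^m]$, and the second is described
by~(\ref{beta}). Thus $c_n$ lies in $x^{2^n}+\FF_2[x^{2^{n+1}}]$, and
Proposition~\ref{congruence} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BL} B.\ Bhatt and J.\ Lurie,
The prismatization of $p$-adic formal schemes, arXiv:2201.06124.

\bibitem{BS} B.\ Bhatt and P.\ Scholze,
Prisms and prismatic cohomology, Ann.\ of Math.\ (2) 196 (2022), 1135--1275.

\bibitem{Ch} A.\ Chatzistamatiou,
$q$-crystals and $q$-connections, arXiv:2010.02504.

\bibitem{Drinfeld} V.\ Drinfeld, Prismatization, arXiv:2005.04746.

\bibitem{GLQ} M.\ Gros, B.\ Le Stum, and A.\ Quir\'os,
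Twisted differential operators and $q$-crystals, in
{\em $p$-adic Hodge Theory, Singular Varieties, and Non-Abelian Aspects},
Simons Symposia, Springer, 2023.

\bibitem{Haz} M.\ Hazewinkel,
{\em Formal Groups and Applications}, Academic Press, 1978.

\bibitem{MT} M.\ Morrow and T.\ Tsuji,
Generalised representations as $q$-connections in integral $p$-adic Hodge
theory, arXiv:2010.04059.

\bibitem{Pridham} J.\ P.\ Pridham,
On $q$-de Rham cohomology via $\Lambda$-rings,
Math.\ Ann.\ 375 (2019), 425--452.

\bibitem{Scholze} P.\ Scholze,
Canonical $q$-deformations in arithmetic geometry,
Ann.\ Fac.\ Sci.\ Toulouse Math.\ (6) 26 (2017), 1163--1192.

\bibitem{SW} A.\ V.\ Shepler and S.\ Witherspoon,
Quantum differentiation and chain maps of bimodule complexes,
Algebra Number Theory 5 (2011), 339--360; arXiv:0911.0917.

\bibitem{Wagner} F.\ Wagner,
$q$-Hodge complexes over the Habiro ring, preprint, 2025.

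\end{thebibliography}

\end{document}
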